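\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\eps{\varepsilon}
\def\Cycl{\operatorname{Cycl}}
\def\ord{\operatorname{ord}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\title{Perturbations of hyperbolic polycycles\\ with arbitrarily many saddles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We bound explicitly the number of limit cycles born from a monodromic polycycle with any number of hyperbolic saddles, under an arbitrary smooth deformation, in terms of the order of the displacement map or of its Melnikov function. In particular, the number of saddles and the order of a single Abelian integral bound the cyclicity of a Hamiltonian polycycle, alien cycles included. The number of alien cycles can be exponential in the number of saddles.
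\end{abstract}

\tableofcontents

\section{Introduction}

Roussarie's approach to the 16th Hilbert problem \cite{R98} reduces the counting of limit cycles to the study of the cyclicity of limit periodic sets. For a periodic orbit this study is elementary. The cyclicity is at most the order of contact of the return map with the identity or, when the return map is the identity, the order of the zero of the Melnikov function. Data of the same kind bound the cyclicity of a saddle loop \cite{R86}. Is this still true for a polycycle with several saddles?

The difficulty is that the connections break independently, so that the perturbed return map has several singular points, at very different distances from each other. Caubergh, Dumortier and Roussarie \cite{CDR,DR} discovered that already a two-saddle loop of a perturbed Hamiltonian system
\begin{equation}\label{ham}
dH+\eps\omega=0
\end{equation}
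can produce ``alien'' limit cycles, which correspond to no zero of the Abelian integral. The explicit bound of Binyamini, Novikov and Yakovenko for the infinitesimal 16th Hilbert problem leaves out the cycles born from polycycles, and their number is listed as an open problem in \cite[Section 1.3]{BNY}.

For two saddles much is known, see \cite{Mo94,DR,G11,G13}. Extending Petrov's use of the argument principle \cite{Pe}, Gavrilov \cite{G11} bounded the cyclicity of a Hamiltonian two-saddle loop by the orders of several Melnikov functions, attached to the return map and to the holonomies of the separatrices. In this way Gavrilov and Iliev \cite{GI} obtained the bound three in the quadratic case. Their method depends on writing the displacement map as a difference of two Dulac maps.

For an arbitrary number of saddles, the results known to us are of two kinds. Those of the first kind assume that the polycycle is generic (Mourtada \cite{Mo91}) or that the family is generic (Ilyashenko and Yakovenko \cite{IY95}, and Kaloshin \cite{Ka}, whose bound is $2^{25p^2}$ for $p$ parameters). Those of the second kind assert finiteness and give no bound. Mourtada's preprint \cite{Mo09} does so for hyperbolic polycycles in analytic families. A recent preprint of OpenAI \cite{O} does so for polynomial fields of a given degree, and Gulkanov \cite{Gu} derives from it finiteness in generic smooth families. We shall not use these results.

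In this paper we answer the above question affirmatively for all monodromic hyperbolic polycycles, with an explicit bound (Theorem \ref{main}). The deformation need be neither generic nor analytic. Thus a polycycle whose return map is not infinitely tangent to the identity has a cyclicity bound common to all its $C^\infty$ deformations. In the case (\ref{ham}), the Abelian integral does not count the limit cycles, but its order does bound their number. The bound is polynomial in this order, and roughly doubly exponential in the number of saddles. We show in the Appendix that one exponential is unavoidable.

Two global consequences are given in Section \ref{global}. We extend the bound of \cite{BNY} to monodromic polycycles with non-degenerate saddles, and we obtain a short proof of Mourtada's finiteness theorem. Polycycles without a return map and degenerate singular points are not treated.

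\section{Statement of the results}

Let $X_\lambda$ be a $C^\infty$ family of plane vector fields, depending on finitely many small parameters $\lambda$. Let $\Gamma$ be a polycycle of $X_0$ passing successively through hyperbolic saddles $S_1,\dots,S_k$, not necessarily distinct. We always suppose that $\Gamma$ is monodromic, that is, it has a return map on one side. Let $r_i(\lambda)$ be the absolute value of the ratio of the negative to the positive eigenvalue at $S_i$, and put
$$
R=2\prod_{i=1}^k\max\{r_i(0),1/r_i(0)\}.
$$
Take a cross-section $\sigma_i$ to the connection arriving at $S_i$. Choose on it a coordinate, smooth in $\lambda$, which vanishes on the stable separatrix of $S_i$ and is positive on the side of the return map. Let $f_i(\cdot,\lambda)$ be the Dulac map from the positive part of $\sigma_i$ to the next cross-section, and put
$$
x_1=x,\qquad x_{i+1}=f_i(x_i,\lambda),\qquad \Delta(x,\lambda)=x_{k+1}-x .
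$$
The displacement map $\Delta$ is smooth on the set $\Omega$ of small $(x,\lambda)$ for which $x_1,\dots,x_k>0$. Its isolated zeros in $x$ are the limit cycles which follow $\Gamma$. The cyclicity $\Cycl(\Gamma,X_\lambda)$ is the supremum of the integers $Z$ such that, for some sequence $\lambda_n\to0$, the function $\Delta(\cdot,\lambda_n)$ has $Z$ isolated zeros tending to $0$.

Suppose that $\lambda=(\eps_1,\dots,\eps_m,\mu)$ and
\begin{equation}\label{div}
\Delta=\eps_1^{d_1}\cdots\eps_m^{d_m}\,\Phi,\qquad \Phi\in C^\infty(\Omega),\qquad M(x)=\Phi(x,0),
\end{equation}
where the $d_h$ are positive integers with sum $|d|$. We allow $m=0$, in which case (\ref{div}) is no restriction and $M$ is the displacement map of $X_0$. For $m>0$ the return map of $X_0$ is the identity, and $M$ is the Melnikov function. Given an integer $\nu\ge0$, we say that $M$ has \emph{order at most $\nu$} if $M(x)$ is not $o(x^\nu)$ as $x\to+0$.

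Throughout the paper, $C$ denotes absolute constants, which can be computed from the proofs and may change from line to line.

\begin{theorem}\label{main}
If (\ref{div}) holds and $M$ has order at most $\nu$, then
$$
\Cycl(\Gamma,X_\lambda)\le\big(R(\nu+|d|+1)\big)^{(Ck)^{k+m+1}} .
$$
\end{theorem}

\begin{corollary}\label{abs}
If the displacement map of $X_0$ has order at most $\nu$, then the cyclicity of $\Gamma$ in every $C^\infty$ deformation is at most $(R(\nu+1))^{(Ck)^{k+1}}$.
\end{corollary}

For instance, one can take $\nu=1$ whenever $r_1(0)\cdots r_k(0)\ne1$, whatever the resonances.

Consider now (\ref{ham}), where $H$ is smooth and the form $\omega$ depends smoothly on $\lambda=(\eps,\mu)$. Let $\Gamma\subset\{H=0\}$, and let $\delta(h)\subset\{H=h\}$, $h>0$, be the adjacent ovals. Here $R=2$. In the coordinate $h$ the return map is
\begin{equation}\label{mel}
h\mapsto h+\eps^d\big(M_d(h)+O(|\lambda|)\big).
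\end{equation}
This always holds with $d=1$ and $M_1(h)=-\int_{\delta(h)}\omega|_{\lambda=0}$, and it may hold with a larger $d$. The functions $M$ and $M_d$ differ by a smooth change of variable and a smooth non-vanishing factor. We obtain

\begin{corollary}\label{hamcor}
If (\ref{mel}) holds and $M_d$ has order at most $\nu$, then at most $(2\nu+2d+2)^{(Ck)^{k+2}}$ limit cycles of (\ref{ham}) bifurcate from $\Gamma$.
\end{corollary}

The following lower bound is proved in the Appendix.

\begin{theorem}\label{lower}
Let $\Gamma$ be a monodromic polycycle of $dH=0$ with $k$ distinct non-degenerate saddles, and let $\nu\ge2$. There is a $C^\infty$ family of forms $\omega=\omega_\mu$, $\mu\in(\R,0)$, with $M_1(h)=h^\nu$, for which the cyclicity of $\Gamma$ in (\ref{ham}) is at least $2^k(\nu-1)+1$.
\end{theorem}

In such a family the Abelian integral has an expansion in $1,h\log h,h,\allowbreak h^2\log h,h^2,\dots$, as for a saddle loop, so at most $2\nu$ of its zeros tend to $0$. For large $k$, almost all these limit cycles are therefore alien.

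\subsection{Outline of the proof of Theorem \ref{main}}

\subsubsection{Critical scales and elementary models}
Let $t=e^z$ be the distance from $x$ to the end of the domain of $\Delta(\cdot,\lambda)$. We approximate $\Phi$, up to $O(t^N)$, by an elementary function, which we call a model of accuracy $N$. Khovanskii's theorem bounds the number of its zeros by an explicit $K(N)$. The use of this theorem for polycycles is classical, see \cite{IY95,Ka}. The model is useful only where $\Phi$ is much larger than $t^N$. Our main task is therefore to bound $\Phi$ from below by a fixed power of $t$ at \emph{all} scales. The hypothesis on $M$ gives such a bound at one scale.

\subsubsection{The argument principle in a tall rectangle}
Khovanskii's theorem also shows that a model decreases no faster than $t^{K(N)}$. This is not enough, because $K(N)$ is much larger than $N$. However, between two consecutive critical scales, of which there are fewer than $k+m$, the models continue analytically to arbitrarily tall rectangles in the $z$-plane. We take two models, a coarse one and a fine one. On the right side of the rectangle their arguments have almost the same increment. The contribution of the horizontal sides is bounded independently of the height. By the argument principle, the decay of the \emph{fine} model is then controlled by the complexity of the \emph{coarse} one. This is a version of the convexity of the Jensen function of an almost periodic function \cite{JT}. It carries the lower bound from each critical scale to the next.

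\section{Elementary models of the displacement map}\label{models}

\subsection{The Dulac maps and the critical scales}

We use the expansion of the Dulac map, which goes back to Roussarie \cite{R86}, in the form proved by Mar\'{\i}n and Villadelprat \cite[Theorem A]{MV}; see also \cite[Section 1]{MV2}.

\begin{lemma}[\cite{MV}]\label{dulac}
For every integer $L>R$ we have $f_i=b_i(\lambda)+E_i(x,\lambda)+\rho_i(x,\lambda)$, where $b_i$ is smooth, $b_i(0)=0$, and:
\begin{enumerate}
\item For each $p,\beta$, we have $\partial_x^p\partial_\lambda^\beta\rho_i=O(x^{L-p})$ uniformly for small $x>0$ and $\lambda$.
\item $E_i$ is a finite sum of terms $c(\lambda)x^{u+vr_i(\lambda)}\varpi^w$, with $c$ smooth and integers $u,w\ge0$, $v\ge1$ such that $u+vr_i(0)\le L$. If $r_i(0)$ is irrational, then $w=0$. If $r_i(0)=p_0/q_0$ in lowest terms, then $wp_0\le u$ and
$\varpi=\int_x^1s^{q_0r_i(\lambda)-p_0-1}ds$.
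\item The term with $(u,v)=(0,1)$ is $A_i(\lambda)x^{r_i(\lambda)}$, where $A_i>0$.
\end{enumerate}
\end{lemma}

In particular, as $(x,\lambda)\to0$,
\begin{equation}\label{der}
\partial_xf_i=A_ir_ix^{r_i-1}(1+o(1)),\qquad \partial_x^p\partial_\lambda^\beta f_i=O(x^{-p}).
\end{equation}

In Sections \ref{models} and \ref{proof} we assume the hypotheses of Theorem \ref{main}. We fix a sequence $\lambda_n\to0$ such that $\Delta(\cdot,\lambda_n)$ has $Z\ge1$ isolated zeros tending to $0$. No $\eps_h$ vanishes at $\lambda_n$, by (\ref{div}). We usually omit the index $n$, writing for example $r_i$ for $r_i(\lambda_n)$, and we pass freely to subsequences. The symbols $O$, $o$, $\asymp$ refer to $n\to\infty$. Their constants may depend on the family, on the sequence and on auxiliary integers such as $L$. These constants will not enter the final bound.

Since the $f_i$ are increasing, the domain of $\Delta(\cdot,\lambda_n)$ is an interval. Let $a_1\ge0$ be its left end, and put
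$$
x=a_1+t,\qquad t=e^z,\qquad G(z)=\Phi(a_1+e^z,\lambda_n).
$$
For $i\le k$ write $x_i=a_i+y_i(z)$, where $a_i\ge0$ is the limit of $x_i$ as $t\to0$. All the $a_i$ tend to $0$, and at least one of them is equal to $0$. By (\ref{der}), $y_{i+1}\asymp y_i(a_i+y_i)^{r_i-1}$. Hence, for small $t$,
\begin{equation}\label{size}
t^R=O(y_i),\qquad y_i=O(t^{1/R}),\qquad \frac{d\log y_i}{dz}\asymp1 .
\end{equation}

Put $\kappa=2kR^2$. The \emph{critical scales} are the solutions of $y_i(z)=a_i$, for those $i$ with $a_i>0$, and the numbers $\kappa^{-1}\log|\eps_h|$. There are at most $k+m-1$ of them, and they tend to $-\infty$. We may assume that the set $\{i:a_i>0\}$ is independent of $n$, and that all differences of critical scales have finite or infinite limits. Group together the scales whose differences stay bounded, and choose one from each group. We get $s_1>\dots>s_\ell$, with $0\le\ell\le k+m-1$.

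We add two more scales. Choose $\xi_n\to+0$ such that $|M(\xi_n)|/\xi_n^\nu$ is bounded away from $0$. Replace $\lambda_n$ by a subsequence tending to zero fast enough with respect to $\xi_n$, and put $s_0=\log(\xi_n-a_1)$. Then $s_0\to-\infty$, the $Z$ zeros of $G$ lie to the left of $s_0$, the difference between $s_0$ and every critical scale tends to $+\infty$, and
\begin{equation}\label{start}
e^{\nu s_0}=O(|G(s_0)|).
\end{equation}
Finally choose $s_{\ell+1}$ to the left of the $Z$ zeros, with $s_\ell-s_{\ell+1}\to\infty$. The zeros lie in the intervals
$$
I_j=[s_{j+1},s_j],\qquad 0\le j\le\ell,
$$
whose lengths tend to infinity.

\subsection{The models in a complex domain}

Fix an integer $L>R$. In $f_i(\cdot,\lambda_n)=b_i+E_i+\rho_i$ replace $\rho_i$ by its Taylor polynomial of degree $L-1$ at $a_i$ (by zero if $a_i=0$). The resulting function $\tilde f_i$ is a polynomial in $x,x^{-1},x^{r_i},\log x$, of degree at most $CRL$. Its coefficients need not be bounded in $n$. Put
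\begin{equation}\label{chain}
\tilde x_1=a_1+e^z,\qquad \tilde x_{i+1}=\tilde f_i(\tilde x_i),\qquad \zeta_i=\log\tilde x_i .
\end{equation}
Let $\theta=1/R$, and consider the half-strip and the rectangles
$$
\Pi=\{\Re z<s_0/2,\ |\Im z|<\theta\},
$$
$$
\mathcal R_j=\{s_{j+1}+T<\Re z<s_j-T,\ |\Im z|<Y_0\}.
$$
By a \emph{band} we mean either $\Pi$, or the intersection of $\mathcal R_j$ with an open horizontal strip of height $3\theta$.

\begin{lemma}\label{domain}
For every $Y_0>1$ there is $T>0$ such that, for large $n$, the functions $\zeta_1,\dots,\zeta_k$ continue holomorphically from the real axis to $\Pi\cup\mathcal R_j$. On every band, each of the functions $\Im z$, $\Im\zeta_i$, $r_i\Im\zeta_i$ has oscillation less than $2$.
\end{lemma}

\begin{proof}
By Lemma \ref{dulac}, the derivative of the Taylor polynomial of $\rho_i$ is $O(|x|^{L-1})$ for $|x|\ge a_i/2$. Therefore
\begin{equation}\label{cder}
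\tilde f_i'(x)=A_ir_ix^{r_i-1}(1+o(1))
\end{equation}
when $x\to0$ with $|x|\ge a_i/2$ and bounded argument. Write $\tilde x_i=a_i+\tilde y_i$. Since $\tilde f_i(a_i)=a_{i+1}$,
$$
\tilde y_{i+1}=\int_0^1\tilde y_i\,\tilde f_i'(a_i+\tau\tilde y_i)\,d\tau .
$$
If $|\arg\tilde y_i|<1$, the argument of the integrand lies, up to $o(1)$, between $\arg\tilde y_i$ and $r_i\arg\tilde y_i$. By induction, the $\tilde y_i$ are holomorphic, non-zero and uniformly small in $\Pi$, and
$$
\max(1,r_i)\,|\arg\tilde y_i|\le\theta\prod_{h\le i}\max(1,r_h)+o(1)\le\tfrac12+o(1).
$$
As $|\Im\zeta_i|\le|\arg\tilde y_i|$, this proves the claims for $\Pi$. Comparing (\ref{cder}) with (\ref{der}), we also get $\tilde y_i/y_i\to1$ uniformly on $\Pi\cap\R$.

Let now $z\in\mathcal R_j$, with $T$ and $n$ large. By (\ref{size}) and the choice of the critical scales, the ratio $a_i/y_i(\Re z)$ is either large throughout $\mathcal R_j$ or small throughout $\mathcal R_j$. For $\tilde y_i$ of bounded argument we have
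$$
\begin{array}{lll}
\tilde x_i\approx a_i,&\tilde y_{i+1}\approx A_ir_ia_i^{r_i-1}\tilde y_i,&\mbox{if $a_i/|\tilde y_i|$ is large},\\[1mm]
\tilde x_i\approx\tilde y_i,&\tilde y_{i+1}\approx A_i\tilde y_i^{\,r_i},&\mbox{if $a_i/|\tilde y_i|$ is small},
\end{array}
$$
where $\approx$ means equality up to a factor arbitrarily close to $1$. By induction, $\log\tilde y_i$ and $\zeta_i$ continue to $\mathcal R_j$, we have $|\tilde y_i(z)|\approx y_i(\Re z)$, and $\arg\tilde y_i$ is close to $\gamma_i\Im z$. Here $\gamma_i$ is the product of those $r_h$, $h<i$, for which the second case occurs. So $\Im\zeta_i$ is close to $0$ or to $\gamma_i\Im z$. It remains to note that $\gamma_i$ and $r_i\gamma_i$ are at most $R/2+o(1)$.
\end{proof}

A \emph{model of degree $D$} is a polynomial $F(z)$ of degree at most $D$ in the functions $\tilde x_i,\tilde x_i^{-1},\tilde x_i^{r_i},\zeta_i$, $1\le i\le k$, with arbitrary coefficients depending on $n$. We require that $D$ also bound the degrees of the $\tilde f_i$.

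\begin{lemma}\label{khov}
There is an integer $K\le(2^kD)^{Ck}$ with the following properties, for every model $F$ of degree $D$.
\begin{enumerate}
\item If $F$ is not constant, it takes every value at most $K$ times in a band, counting multiplicities.
\item Along a horizontal or vertical segment in a band, on which $F\ne0$, the increment of $\arg F$ is at most $\pi(K+1)$ in absolute value.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Khovanskii's theorem \cite[\S1.4]{Kh}. Consider $u$ equations in $u$ real unknowns, which are polynomial of degree at most $g$ in the unknowns, in the exponentials of $v$ linear forms, and in the sines and cosines of $w$ linear forms. In the region where the last $w$ forms are less than $\pi/2$ in absolute value, the number of non-degenerate solutions is at most
$$
g^u(ug+w+1)^{v+w}\,2^{(v+w)^2}.
$$
Take as unknowns the real and imaginary parts of $z,\zeta_1,\dots,\zeta_k$. The relations (\ref{chain}), with $\tilde x_i=e^{\zeta_i}$, give $2k$ real equations, whose Jacobian with respect to the $\zeta_i$ is non-zero. Add either the two real equations $F=c$, or the equation of the segment together with $\Re(cF)=0$, where $|c|=1$. We obtain a system of the above form with
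$$
u=2k+2,\qquad v=3k+1,\qquad w=2k+1,\qquad g=2D .
$$
By Lemma \ref{domain}, after a translation of the unknowns all solutions coming from a given band lie in the required region. Let $K$ be the resulting bound.

Multiple solutions of $F=c$ split into simple ones when $c$ is slightly moved, which gives the first claim. If the increment of $\arg F$ exceeded $\pi(K+1)$ in absolute value, then $\Re(cF)$ would have more than $K$ zeros on the segment for every $c$. For generic $c$ they are simple, which gives the second claim.
\end{proof}

We shall combine this with a classical fact on quasi-normal families, due to Montel.

\begin{lemma}\label{montel}
Let $F_n$ be holomorphic in a domain $W\supset[-1,1]$, with $\max_{[-1,1]}|F_n|\to1$. Suppose that each $F_n$ is constant or takes every value at most $K$ times, with $K$ independent of $n$. Then a subsequence converges locally uniformly in $W$ to a holomorphic function $\varphi\not\equiv0$.
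\end{lemma}

\begin{proof}
We may assume that the $F_n$ are not constant, and that the points where $F_n\in\{0,1\}$ accumulate in $W$ only at a finite set. Outside this set, a subsequence converges by Montel's theorem. The limit is not $\infty$, because of the bound on $[-1,1]$. By the maximum principle the convergence extends to $W$, and then $\max_{[-1,1]}|\varphi|=1$.
\end{proof}

\subsection{Approximation by models}

\begin{lemma}\label{approx}
For every $j$ and every integer $N\ge1$ there are $L$ and a model $F$ of degree at most $Ck^2R^4(N+|d|)^2$ such that
$$
\frac{d^p}{dz^p}(G-F)=O(e^{Nz}),\qquad 0\le p\le N,
$$
uniformly on $[s_{j+1}-1,s_j+1]$.
\end{lemma}

\begin{proof}
By the chain rule, a derivative of order $q\ge1$ of $x_{k+1}$ with respect to $(x,\lambda)$ is a universal polynomial in the quantities
\begin{equation}\label{factors}
(\partial_x^p\partial_\lambda^\beta f_i)(x_i,\lambda),\qquad p+|\beta|\ge1 .
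\end{equation}
In each monomial, the factors with a given $i$ have total order at most $q$, as one sees by induction on $k$. So this polynomial has degree at most $kq$. By (\ref{der}), its value is $O(t^{-kRq})$ wherever $t^R=O(x_i)$ for all $i$.

\emph{Step 1: division by the parameters.} Let $\Lambda$ be the set of those $h$ for which $\kappa^{-1}\log|\eps_h|\le s_{j+1}+O(1)$. On our interval,
$$
\eps_h=O(t^\kappa)\ \mbox{ for }h\in\Lambda,\qquad 1/\eps_h=O(t^{-\kappa})\ \mbox{ for }h\notin\Lambda .
$$
For $\tau\in[0,1]^\Lambda$, let $\lambda(\tau)$ be obtained from $\lambda_n$ by replacing $\eps_h$ with $\tau_h\eps_h$, $h\in\Lambda$. By (\ref{der}), $f_i$ is Lipschitz in $\lambda$, and $f_i(\cdot,\lambda_n)$ is H\"older with exponent $\min(1,r_i)$. Hence replacing $\lambda_n$ by $\lambda(\tau)$, with $x$ fixed, changes each $x_i$ by $O(t^{\kappa/R})=o(t^R)$. By (\ref{size}), the point $(x,\lambda(\tau))$ lies in $\Omega$, and $t^R=O(x_i)$ there. Taylor's formula and (\ref{div}) now give
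$$
\Phi(x,\lambda_n)\prod_{h\notin\Lambda}\eps_h^{d_h}=
\int_{[0,1]^\Lambda}\Big(\prod_{h\in\Lambda}\partial_{\eps_h}^{d_h}\Big)\Delta(x,\lambda(\tau))\prod_{h\in\Lambda}\frac{(1-\tau_h)^{d_h-1}}{(d_h-1)!}\,d\tau .
$$
If $\Lambda$ is empty, the right-hand side means $\Delta(x,\lambda_n)$. Expand the derivative of $\Delta$ in powers of $\lambda(\tau)-\lambda_n$, with remainder of order $q=3|d|+2N$. We get
\begin{equation}\label{taylor}
\Phi(x,\lambda_n)=\sum_{|\beta|\le4|d|+2N}c_\beta\,\partial_\lambda^\beta\Delta(x,\lambda_n)+\mbox{remainder},
\end{equation}
where the $c_\beta$ do not depend on $x$ and are $O(t^{-\kappa|d|})$. Since $kR\le\kappa/2$, the remainder and its first $N$ derivatives in $x$ are
$$
O\big(t^{\kappa q-kR(q+|d|+N)-\kappa|d|}\big)=O(t^N).
$$

\emph{Step 2: replacement of the Dulac maps.} Put $Q=4|d|+3N$ and $L=\lceil3kQR^3\rceil$. For $|\beta|\le Q$, let $\tilde f_{i\beta}$ be obtained from $\partial_\lambda^\beta f_i(\cdot,\lambda_n)$ by replacing $\partial^\beta_\lambda\rho_i$ with its Taylor polynomial of degree $L-1$ at $a_i$. Thus $\tilde f_{i0}=\tilde f_i$. The derivatives $\tilde f_{i\beta}^{(p)}$, $p\le Q$, are polynomials in $x,x^{-1},x^{r_i},\log x$ of degree at most $CRL$.

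Define $\tilde\Delta$ in the same way as $\Delta$, using the maps $\sum_\beta\tilde f_{i\beta}(x)(\lambda-\lambda_n)^\beta/\beta!$ instead of the $f_i$. Let $F$ be the sum in (\ref{taylor}) with $\tilde\Delta$ in place of $\Delta$. It is a model of degree at most $CkQRL$, as required.

By Lemma \ref{dulac}, at the point $a_i+y$, $y>0$, the functions $\partial_x^p\partial_\lambda^\beta f_i(\cdot,\lambda_n)$ and $\tilde f_{i\beta}^{(p)}$ differ by $O(y^{L-p})$. Recall that $\tilde y_i/y_i\to1$. From (\ref{der}) and (\ref{size}) we get
$$
\tilde x_{i+1}-x_{i+1}=O\big(t^{-R}|\tilde x_i-x_i|+t^{L/R}\big),
$$
so that $\tilde x_i-x_i=O(t^{L/R-kR})$ for $i\le k+1$. Consequently each quantity (\ref{factors}) of order at most $Q$, taken at $\lambda_n$, differs from $\tilde f_{i\beta}^{(p)}(\tilde x_i)$ by $O(t^\alpha)$, where
$$
\alpha=L/R-(k+Q+1)R\ \ge\ kRQ+\kappa|d|+N .
$$
So the derivatives of $\Delta-\tilde\Delta$ of order at most $Q$ are $O(t^{\alpha-kRQ})$ at $(x,\lambda_n)$. After multiplication by $c_\beta$ they are $O(t^N)$. This proves the estimate for derivatives in $x$, and hence for the powers of $d/dz=t\,d/dx$.
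\end{proof}

We call $F$ a \emph{model of accuracy $N$} on $I_j$. Lemma \ref{khov} holds for it with $K$ replaced by
\begin{equation}\label{KN}
K(N)=\big(2^kR(N+|d|)\big)^{C_0k},
\end{equation}
where $C_0\ge1$ is a fixed absolute constant.

\section{Cyclicity of hyperbolic polycycles}\label{proof}

We now prove Theorem \ref{main}. For real $z$ put $\|G\|_z=\max_{[z-1,z+1]}|G|$. For a sequence $z=z_n\to-\infty$, we write $\ord_zG\le N$ if
$$
\|G\|_z\ge e^{(N+o(1))z}.
$$
By (\ref{start}), $\ord_{s_0}G\le\nu$.

\subsection{From one critical scale to the next}

\begin{proposition}\label{prop}
Let $N\ge0$ be an integer with $\ord_{s_j}G\le N$, and put
$$
N^*=\lceil2R(K(N+1)+1)\rceil .
$$
Then $\ord_zG\le N^*$ for every sequence $z\in I_j$.
\end{proposition}

\begin{proof}
Let $F$ and $F^*$ be models on $I_j$ of accuracies $N+1$ and $N^*+1$. Put $K=K(N+1)$ and $K^*=K(N^*+1)$, and note that $N^*\ge N$. If the claim fails, then for some $\eta\in(0,1)$ we have $\|G\|_z\le e^{(N^*+\eta)z}$ along a subsequence, and hence
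\begin{equation}\label{contra}
\|F^*\|_z=O(e^{(N^*+\eta)z}).
\end{equation}
Since $\pi/2<2$ and $\theta=1/R$, we can fix an integer $q\ge2$ so large that
\begin{equation}\label{height}
\frac{\pi q(K+1)+1+2\pi(K^*+1)}{2(q-1)\theta}\le N^* .
\end{equation}
Apply Lemma \ref{domain} to both models, with $Y_0=q\theta+1$ and a common $T$. Put
$$
W=\{|\Re w|<T+2,\ |\Im w|<\theta\}\cup\{-T-2<\Re w<-T,\ |\Im w|<Y_0\}.
$$
The domain $s_j+W$ is covered by a bounded number of bands.

Let $c=\|G\|_{s_j}$. On $[s_j-1,s_j+1]$ both models differ from $G$ by $O(e^{(N+1)s_j})=o(c)$. By Lemmas \ref{khov} and \ref{montel}, we may assume that $F(s_j+w)/c$ and $F^*(s_j+w)/c$ converge in $W$. The limits agree on $[-1,1]$, so they are \emph{the same} function $\varphi\not\equiv0$.

If $s_j-z$ is bounded along a subsequence, the same argument in a longer piece of $\Pi$ gives $\|F^*\|_z\asymp c$, contrary to (\ref{contra}). So let $s_j-z\to\infty$.

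Choose $Y\in((q-1)\theta,q\theta)$ such that none of the countably many functions $F^*=F_n^*$ vanishes on the lines $\Im z=\pm Y$. For real $u$, denote by $\Sigma_u$ the vertical segment with centre $u$ and length $2Y$, oriented upwards. Choose $v\in(-T-2,-T)$ such that $\varphi\ne0$ on $\Sigma_v$, and put
$$
u_-=z+T+1,\qquad u_+=s_j+v .
$$
For all but finitely many $u\in[u_-,u_+]$, the increment $V(u)$ of $\arg F^*$ along $\Sigma_u$ is defined. We estimate it by means of the rectangle with vertical sides $\Sigma_u$ and $\Sigma_{u_+}$.
\begin{enumerate}
\item The segment $\Sigma_{u_+}$ is a union of $q$ segments, each contained in a band. The increment of $\arg F$ along it is at most $\pi q(K+1)$. As $F^*/F\to1$ on $\Sigma_{u_+}$, we get $V(u_+)\le\pi q(K+1)+1$.
\item Each horizontal side lies in one band. The increment of $\arg F^*$ along it is at most $\pi(K^*+1)$ in absolute value.
\item The total increment along the positively oriented boundary is non-negative, because $F^*$ is holomorphic in the rectangle.
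\end{enumerate}
Together with (\ref{height}), this gives $V(u)\le2YN^*$.

Let $J(u)$ be the mean value of $\log|F^*|$ on $\Sigma_u$. It is continuous in $u$. By the Cauchy--Riemann equations, $J'(u)=V(u)/(2Y)\le N^*$ outside a finite set. Therefore
$$
J(u_-)\ge J(u_+)-N^*(u_+-u_-).
$$
The convergence to $\varphi$ gives $J(u_+)=\log c+O(1)$. On the other hand, Lemma \ref{montel}, applied to $F^*(z+w)/\|F^*\|_z$ in the domain $-W$, gives $J(u_-)\le\log\|F^*\|_z+O(1)$ along a subsequence. Thus
$$
\log\|F^*\|_z\ge(N+o(1))s_j-N^*(s_j-z)-O(1)\ge(N^*+o(1))z ,
$$
because $z\le s_j<0$ and $N\le N^*$. This contradicts (\ref{contra}).
\end{proof}

\subsection{The number of zeros}

\begin{proposition}\label{count}
If $\ord_zG\le N$ for every sequence $z\in I_j$, then for large $n$ at most $K(N+1)$ of the $Z$ zeros of $G$ lie in $I_j$.
\end{proposition}

\begin{proof}
It suffices to consider a subsequence along which the number of these zeros is constant and their mutual distances have finite or infinite limits. Group together the zeros whose distances tend to $0$. Let $F$ be a model of accuracy $N+1$.

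Consider a group of $q$ zeros, and let $z$ be one of them. Put $c=\|G\|_z$, and take a model $F^*$ of accuracy $N+1+q$. As in the preceding proof, we may assume that $F(z+w)/c$ and $F^*(z+w)/c$ converge, in a complex neighbourhood of $[-1,1]$, to the same function $\varphi\not\equiv0$. By Lemma \ref{approx} for $F^*$, we have $G(z+w)/c\to\varphi$ in $C^q[-1,1]$. By Rolle's theorem, $\varphi$ has a zero of multiplicity at least $q$ at $0$. By Hurwitz's theorem, $F$ has at least $q$ complex zeros, counted with multiplicities, at distance $o(1)$ from $z$.

Different groups give different zeros of $F$, all in the band $\Pi$. As $F\not\equiv0$, the claim follows from Lemma \ref{khov}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $N_0=\nu$ and $N_{j+1}=\lceil2R(K(N_j+1)+1)\rceil$. By Proposition \ref{prop} and induction on $j$, we have $\ord_zG\le N_{j+1}$ for every sequence $z\in I_j$, in particular for $z=s_{j+1}$. Proposition \ref{count} gives
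$$
Z\le\sum_{j=0}^\ell K(N_{j+1}+1)\le(k+m)N_{k+m+1}.
$$
By (\ref{KN}), the numbers $B_j=2^kR(N_j+|d|+1)$ satisfy $B_{j+1}\le B_j^{Ck}$. Moreover
$$
k+m\le B_0\le\big(R(\nu+|d|+1)\big)^{k+1}.
$$
The stated bound follows from $Z\le B_0B_{k+m+1}$, after increasing $C$.
\end{proof}

\section{Global results}\label{global}

Let $H$ and $\omega$ in (\ref{ham}) be polynomial, of degrees at most $n+1$ and $n$, where $n\ge2$ now denotes the degree. If the Abelian integral does not vanish identically on any family of ovals, then at most $2^{2^{\mathrm{Poly}(n)}}$ limit cycles are born from the non-singular ovals \cite[Theorem 1]{BNY}. Corollary \ref{hamcor} allows us to include the polycycles.

\begin{theorem}\label{poly}
Let $\Gamma$ be a monodromic polycycle of $dH=0$ with non-degenerate saddles, such that $I(h)=\int_{\delta(h)}\omega\not\equiv0$ on the adjacent ovals. Then at most
$$
2^{2^{Cn^2\log n}}
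$$
limit cycles of (\ref{ham}) bifurcate from $\Gamma$. Consequently the bound $2^{2^{\mathrm{Poly}(n)}}$ remains valid when the cycles born from all such polycycles are counted too.
\end{theorem}

In an analytic family, the hypotheses of Theorem \ref{main} always hold after a blow-up of the parameter space. This gives a new proof of the following result.

\begin{theorem}[Mourtada \cite{Mo09}]\label{analytic}
A monodromic hyperbolic polycycle has finite cyclicity in every analytic family.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{poly}]
There are at most $n^2$ non-degenerate saddles, and a monodromic polycycle is determined by any one of its hyperbolic sectors. So both $k$ and the number of polycycles are at most $4n^2$. By Corollary \ref{hamcor}, it suffices to show that $I$ has order at most $n^C$ at $h=0$. We use the Wronskian argument of Marde\v{s}i\'c \cite{Ma}.

After a linear change of the variables $x,y$, the polynomial $H$ contains the monomial $y^{\deg H}$. Modulo an exact form, $\omega=P(x,y)dx$ with $\deg P\le n$. The projection of the complex curve $\{H=h\}$ to the $x$-plane is a covering outside the roots $\xi_i(h)$ of the discriminant of $H-h$ in $y$. There is a set $\Sigma\subset\C$, containing $0$ and with at most $n^C$ points, outside which the distinct roots neither collide nor escape to infinity. Hence $I$ continues along all paths in $\C\setminus\Sigma$, and its branches span a space $\mathcal V$ of dimension at most $n^C$.

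Near $h_0\in\Sigma$, the non-zero $\xi_i$ and $\xi_i-\xi_j$ are Puiseux series, whose orders are at most $n^C$ in absolute value. With respect to $\log(h-h_0)$, the velocities of the roots therefore satisfy $|\dot\xi_i-\dot\xi_j|\le n^C|\xi_i-\xi_j|$. Extend them to a time-dependent vector field in the $x$-plane with Lipschitz constant $n^C$, and transport the projection of the integration cycle by its flow. In any sector at $h_0$, the length of this projection and the values of $x,y$ on the cycle are then $O(|h-h_0|^{-n^C})$. So every element of $\mathcal V$ is $O(|h-h_0|^{-n^C})$ in such sectors. In the same way it is $O(|h|^{n^C})$ in sectors at infinity.

Let $\mathcal W$ be the Wronskian of a basis of $\mathcal V$ containing $I$. The monodromy multiplies it by constants, and by Cauchy's estimates it satisfies growth bounds of the same form. Thus
$$
\mathcal W=p(h)\prod_{h_0\in\Sigma}(h-h_0)^{\alpha(h_0)},
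$$
where $p$ is a polynomial without zeros in $\Sigma$, each $\Re\alpha(h_0)\ge-n^C$, and $\sum\Re\alpha(h_0)\le n^C$. It follows that $\Re\alpha(0)\le n^C$.

As the saddles of $\Gamma$ are non-degenerate, $I=g_1(h)\log h+g_2(h)$ with $g_1,g_2$ holomorphic at $0$. If $I=o(h^\nu)$, then $I^{(q)}=O(h^{\nu-q})$ for all $q$, and so $\mathcal W=O(h^{\nu-n^C})$. This is possible only for $\nu\le n^C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{analytic}]
Choose the cross-sections and their coordinates analytic. As in \cite[Section 2.1]{GI}, we principalize the Bautin ideal, generated by the Taylor coefficients of $\Delta(\cdot,\lambda)$ at a fixed small $x_0>0$. If this ideal is zero, there are no limit cycles. Otherwise Hironaka's theorem gives a proper analytic map $\pi$ from a manifold onto a neighbourhood of $\lambda=0$, such that the pull-back of the ideal is locally generated by a monomial in suitable coordinates. Since $\pi^{-1}(0)$ is compact, it suffices to prove finite cyclicity at each of its points.

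We may therefore assume that (\ref{div}) holds near $(x_0,0)$, with $\Phi$ analytic and $M\not\equiv0$. For fixed $\lambda$ with $\eps_h=0$, the derivatives $\partial_{\eps_h}^q\Delta$, $q<d_h$, vanish near $x_0$, and hence on their whole interval of definition. So (\ref{div}) holds in $\Omega$. By Theorem \ref{main}, it remains to see that $M$ has finite order. For this we follow Ilyashenko's quasi-analyticity argument \cite[\S24]{IY08}, keeping track of the parameters.

In coordinates analytic in $\lambda$, the foliation near $S_i$ is given by Dulac's form
$$
u\partial_u-v\big(r_i(\lambda)+uvB(u,v,\lambda)\big)\partial_v,
$$
with $B$ holomorphic and bounded for $|u|,|v|<3$. Let $\Re z=-\xi\to-\infty$ with $|z|\le\xi^4$, and let $\lambda$ be complex and exponentially small in $\xi$. Lift the path $u=e^{(1-\tau)z}$, $0\le\tau\le1$, to the leaf, starting from $v=1$. Then
$$
\frac{d\log v}{d\tau}=z\big(r_i(\lambda)+uvB\big).
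$$
As long as $|\log v-r_i(0)z\tau|\le1$, the product $uv$ is exponentially small in $\xi$. So this inequality persists, and $\log v=r_i(0)z+o(1)$ at $\tau=1$. Composing with the regular transitions, we get
$$
\log\big(f_i(e^z,\lambda)-b_i(\lambda)\big)=r_i(0)z+O(1).
$$
If $|\lambda|<e^{R\Re z}$, the shifts $b_i(\lambda)$ are negligible at each step of the composition of the $f_i$. Hence, for a large constant $c$, the function $\Delta(e^z,\lambda)$ is holomorphic and bounded for
$$
z\in U=\{\Re z<-c,\ |\Im z|<|\Re z|^3\},\qquad|\lambda|<e^{R\Re z}.
$$
By Cauchy's estimate in $\lambda$, the function $e^{R|d|z}M(e^z)$ is holomorphic and bounded in $U$. The substitution $z=-w-\sqrt{1+w}-c-5$ turns it into a bounded holomorphic function in the half-plane $\Re w>0$. If $M=o(x^\nu)$ for all $\nu$, this function decreases faster than every exponential along the positive axis. By the Phragm\'en--Lindel\"of theorem it vanishes identically, a contradiction.
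\end{proof}

\section{Appendix: exponentially many alien limit cycles}

\begin{proof}[Proof of Theorem \ref{lower}]
We parameterize all cross-sections by $h=H$, and place an additional cross-section $\sigma_{k+1}$ between $S_k$ and $\sigma_1$. Recall that any $C^\infty$-small change of a regular transition map is produced by a $C^\infty$-small change of the field in a flow box.

Choose $\omega_0$, supported in a flow box between $\sigma_{k+1}$ and $\sigma_1$, so that the transition of $dH+\eps\omega_0=0$ between these cross-sections is the time $\eps$ map of $h^\nu\partial_h$. Then $M_1=h^\nu$. Fix a small $\eps\ne0$ and put $\nu_j=2^j(\nu-1)+1$.

\emph{Claim.} For $j=0,\dots,k$ there is an arbitrarily $C^\infty$-small change of the field, supported between $\sigma_1$ and $\sigma_{j+1}$, after which the transition from $\sigma_{k+1}$ to $\sigma_{j+1}$ along $\Gamma$ is regular at $h=0$ and has the form
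$$
P_j(h)=h+c_jh^{\nu_j}+\dots,\qquad c_j\ne0 .
$$
For $j=k$ this transition is a full turn.

The claim holds for $j=0$. Assume it for some $j<k$, and write $q=\nu_j$. Let $A,B$ be polynomials of degree at most $q-1$, with $A(0)=0$ and with coefficients in a bounded set. For small $a>0$ we make three changes between $\sigma_{j+1}$ and $\sigma_{j+2}$. Each of them tends to zero in $C^\infty$ as $a\to0$.

First, before the saddle, we insert the translation $h\mapsto h+a$.

Second, we take Morse coordinates at $S_{j+1}$ in which $H=uv$, the relevant sector is $u,v>0$, and the field is a positive multiple of $u\partial_u-v\partial_v$. To $u\partial_u-v\partial_v$ we add
$$
\chi(u)\chi(v)\,a^qA(uv/a)\,u^{-1}\partial_v,
$$
where $\chi$ is a cut-off function equal to $1$ near $0$. Along the orbits, $S=H/a$ satisfies
$$
\frac{dS}{d\log u}=a^{q-1}\chi(u)\chi(aS/u)A(S).
$$
For small $a$ we have $\int_0^\infty\chi(u)\chi(aS/u)\,du/u=b-\log(aS)$, with a constant $b$. So the passage near the saddle is
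$$
S\mapsto S+a^{q-1}A(S)(b-\log a-\log S)+O(a^{2q-2}\log^2a).
$$
The estimate holds for $S$ near $1$, together with all derivatives in $S$ and in the coefficients of $A$.

Third, after the saddle, we insert the map
$$
h\mapsto h-a+a^q\big(B(h/a-1)+(\log a-b)A(h/a)\big).
$$

Let $P_{j+1}$ be the new transition from $\sigma_{k+1}$ to $\sigma_{j+2}$. Since $q\ge2$, as $a\to0$ we have
$$
\frac{P_{j+1}(as)-as}{a^q}\ \longrightarrow\ \psi(s)=c_js^q+B(s)-A(1+s)\log(1+s)
$$
near $s=0$, with all derivatives in $s$ and in the $2q-1$ coefficients of $A,B$.

For $p\ge q$, the $p$-th derivative of $A(1+s)\log(1+s)$ equals $(1+s)^{1-p}$ times a polynomial of degree at most $q-2$, which is zero only if $A=0$. Taking $p=q$, we see that $B(s)-A(1+s)\log(1+s)=O(s^{2q-1})$ only for $A=B=0$. So the map
$$
(A,B)\mapsto\big(\psi(0),\psi'(0),\dots,\psi^{(2q-2)}(0)\big)
$$
is an affine isomorphism, and there is a unique pair $(A,B)$ with $\psi=O(s^{2q-1})$. For this pair $\psi$ is not $O(s^{2q})$. Otherwise, taking $p=q+1$, we would get $A=0$, and $\psi$ would be a polynomial of degree exactly $q$ with a zero of order $2q$. By the inverse function theorem, for small $a$ there is a nearby pair $(A,B)$ for which $P_{j+1}(h)-h$ has a zero of order exactly $2q-1=\nu_{j+1}$. The claim is proved.

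For $j=k$ we obtain a limit cycle of multiplicity $\nu_k$, arbitrarily close to $\Gamma$. One more small change in a flow box splits it into $\nu_k$ hyperbolic cycles. Do this for $\eps=1/n$, for all large $n$. We get forms $\omega^{(n)}$ with $\|\omega^{(n)}-\omega_0\|_{C^n}\le2^{-n^2}$, such that $dH+\omega^{(n)}/n=0$ has $\nu_k$ limit cycles tending to $\Gamma$. Take a smooth function $\chi_1$ supported in $(3/4,5/4)$, with $\chi_1(1)=1$. The family
$$
\omega_\mu=\omega_0+\sum_n\chi_1(2^n\mu)\,(\omega^{(n)}-\omega_0)
$$
is $C^\infty$ and equals $\omega^{(n)}$ at $\mu=2^{-n}$.
\end{proof}

\noindent{\bf Remark.} The dependence on $R$ in Corollary \ref{abs} cannot be removed either. Glue four linear saddles with ratios $q,4,\frac12,\frac1q$, where $q$ is a positive integer, by translations chosen so that the return map is
$$
P_a(x)=g_a(x^q)^{1/q},\qquad g_a(y)=\big((y+a)^4-a^4+4a^6\big)^{1/2}-2a^3 .
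$$
Then $P_0(x)=x^2$, so $k=4$ and $\nu=1$. For $a>0$ we have $g_a(y)=y+O(y^2)$, and hence $P_a(x)=x+O(x^{q+1})$. Composing with a suitable polynomial map of degree $q$, close to the identity, produces $q$ limit cycles. If $x^q$ is replaced by $e^{-1/x}$, the transition of a saddle-node, the same construction gives $P_0(x)=x/2$, while $P_a$ is infinitely tangent to the identity. Thus Corollary \ref{abs} does not extend to polycycles with saddle-nodes.

\begin{thebibliography}{99}
\bibitem{BNY} G. Binyamini, D. Novikov, S. Yakovenko, On the number of zeros of Abelian integrals, Invent. Math. 181 (2010), 227--289.
\bibitem{CDR} M. Caubergh, F. Dumortier, R. Roussarie, Alien limit cycles near a Hamiltonian 2-saddle cycle, C. R. Math. Acad. Sci. Paris 340 (2005), 587--592.
\bibitem{DR} F. Dumortier, R. Roussarie, Abelian integrals and limit cycles, J. Differential Equations 227 (2006), 116--165.
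\bibitem{G11} L. Gavrilov, On the number of limit cycles which appear by perturbation of Hamiltonian two-saddle cycles of planar vector fields, Bull. Braz. Math. Soc. 42 (2011), 1--23.
\bibitem{G13} L. Gavrilov, On the number of limit cycles which appear by perturbation of two-saddle cycles of planar vector fields, Funct. Anal. Appl. 47 (2013), 174--186.
\bibitem{GI} L. Gavrilov, I. D. Iliev, Perturbations of quadratic Hamiltonian two-saddle cycles, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 32 (2015), 307--324.
\bibitem{Gu} A. Gulkanov, A solution of the Hilbert--Arnold problem, preprint, arXiv:2612.11525 (2026).
\bibitem{IY95} Yu. Ilyashenko, S. Yakovenko, Finite cyclicity of elementary polycycles in generic families, Amer. Math. Soc. Transl. Ser. 2, 165 (1995), 21--95.
\bibitem{IY08} Yu. Ilyashenko, S. Yakovenko, Lectures on analytic differential equations, Grad. Stud. Math. 86, Amer. Math. Soc., 2008.
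\bibitem{JT} B. Jessen, H. Tornehave, Mean motions and zeros of almost periodic functions, Acta Math. 77 (1945), 137--279.
\bibitem{Ka} V. Kaloshin, The existential Hilbert 16-th problem and an estimate for cyclicity of elementary polycycles, Invent. Math. 151 (2003), 451--512.
\bibitem{Kh} A. G. Khovanskii, Fewnomials, Transl. Math. Monogr. 88, Amer. Math. Soc., 1991.
\bibitem{Ma} P. Marde\v{s}i\'c, An explicit bound for the multiplicity of zeros of generic Abelian integrals, Nonlinearity 4 (1991), 845--852.
\bibitem{MV} D. Mar\'{\i}n, J. Villadelprat, Asymptotic expansion of the Dulac map and time for unfoldings of hyperbolic saddles: general setting, J. Differential Equations 275 (2021), 684--732.
\bibitem{MV2} D. Mar\'{\i}n, J. Villadelprat, Asymptotic expansion of the Dulac map and time for unfoldings of hyperbolic saddles: coefficient properties, J. Differential Equations 404 (2024), 43--107.
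\bibitem{Mo91} A. Mourtada, Cyclicit\'e finie des polycycles hyperboliques de champs de vecteurs du plan. Algorithme de finitude, Ann. Inst. Fourier 41 (1991), 719--753.
\bibitem{Mo94} A. Mourtada, Degenerate and non-trivial hyperbolic polycycles with two vertices, J. Differential Equations 113 (1994), 68--83.
\bibitem{Mo09} A. Mourtada, Action de d\'erivations irr\'eductibles sur les alg\`ebres quasi-r\'eguli\`eres d'Hilbert, preprint, arXiv:0912.1560 (2009).
\bibitem{O} OpenAI, Uniform bounds for planar polynomial limit cycles, preprint (2026), github.com/openai/math.
\bibitem{Pe} G. S. Petrov, The Chebyshev property of elliptic integrals, Funct. Anal. Appl. 22 (1988), 72--73.
\bibitem{R86} R. Roussarie, On the number of limit cycles which appear by perturbation of separatrix loop of planar vector fields, Bol. Soc. Brasil. Mat. 17 (1986), 67--101.
\bibitem{R98} R. Roussarie, Bifurcation of planar vector fields and Hilbert's sixteenth problem, Progr. Math. 164, Birkh\"auser, 1998.
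\end{thebibliography}
\end{document}
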